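# Absolutely continuous spectrum of compact Lie group extensions: the $L\log L$ threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider skew products over a transformation that commutes with a flow, with fibre a compact Lie group. If the derivative of the cocycle along the flow belongs to $L\log L$, then the spectrum is purely absolutely continuous on the whole orthocomplement of the kernel of the degree. No continuity of the derivative, uniform convergence or invertibility of the degree is needed. In particular, every $C^1$ Anzai skew product of nonzero degree has countable Lebesgue spectrum on the orthocomplement of the base. The class $L\log L$ cannot be replaced by $L\log^sL$ with $s<1$. Moreover, over every irrational rotation, a generic absolutely continuous cocycle of nonzero degree has singular spectrum.

## 1. Introduction

### Setting

Let $(X,\mu)$ be a standard probability space with a jointly measurable measure-preserving flow $(F_t)$. Let $T$ be an invertible measure-preserving map commuting with the flow, for example $T=F_1$. For a compact Lie group $G$ and a measurable $\phi:X\to G$, put
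$$T_\phi(x,g)=(Tx,g\phi(x)).$$
By the Peter–Weyl theorem, the Koopman operator of $T_\phi$ is the direct sum, over irreducible representations $\pi$, of $d=\dim\pi$ copies of
$$Uf=\Phi\cdot(f\circ T),\qquad f\in L^2(X;\mathbb C^d),\qquad \Phi=\pi\circ\phi .$$

We study $U$ for an arbitrary measurable $\Phi:X\to\mathrm U(d)$. An integrable Hermitian matrix function $M$ is the *derivative* of $\Phi$ if, for a.e. $x$, the map $t\mapsto\Phi(F_tx)$ is locally absolutely continuous and
$$\tfrac{d}{dt}\Phi(F_tx)=iM(F_tx)\Phi(F_tx)\quad\text{for a.e. }t.$$
Put
$$\Phi_n=\Phi\,(\Phi\circ T)\cdots(\Phi\circ T^{n-1}),\qquad \mathcal UY=\Phi\,(Y\circ T)\,\Phi^{-1},\qquad S_n=\sum_{j=0}^{n-1}\mathcal U^jM .$$
Then $S_n$ is the derivative of $\Phi_n$. Birkhoff's theorem, applied to $gM(x)g^{-1}$ on $X\times\mathrm U(d)$, shows that the *degree*
$$D=\lim_{n\to\infty}S_n/n$$
exists a.e. and satisfies $\mathcal UD=D$. This notion comes from [F2, Kar, T3].

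Let $P(x)$ be the orthogonal projection onto $(\ker D(x))^\perp$. Multiplication by $P$ commutes with $U$.

### Previous results

**Circle extensions of rotations.** Anzai [An] treated affine cocycles. Iwanik, Lemańczyk and Rudolph [ILR] proved Lebesgue spectrum for absolutely continuous cocycles of nonzero degree whose derivative has bounded variation. Other sufficient conditions appear in [Iw, F1], and a Dini-continuous derivative suffices [T1]. To my knowledge, no earlier result covers all $C^1$ cocycles.

For merely absolutely continuous cocycles of nonzero degree, $U$ is mixing [ILR]. Whether its spectrum can be singular is listed as an open question by Kanigowski and Lemańczyk [KL, §4.1].

**The group $\mathrm{SU}(2)$.** For $C^1$ cocycles of nonzero degree over a circle rotation, Frączek [F2] showed that the spectrum has a discrete part and a mixing part. He obtained Lebesgue spectrum in the even-dimensional representations when $\phi$ is $C^2$, $S_n/n$ converges uniformly, and the derivatives of $S_n/n$ are bounded in $L^1$. For smooth or analytic one-frequency cocycles there are also conjugacy theorems [Kar, HPZ].

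**General groups.** Tiedra de Aldecoa [T2, Theorem 3.5] proved that $U$ is absolutely continuous under two assumptions. First, $M$ satisfies a uniform Dini condition. Second, $D_aS_N/N\ge\lambda>0$ everywhere, for some $N$ and some constant real diagonal matrix $D_a$ commuting with $\Phi$. These assumptions give $D_aD\ge\lambda$, so $P=1$.

In [T3] he proved that $U$ is mixing on $\operatorname{Ran}P$ for $C^1$ cocycles. Absolute continuity is obtained there when $S_n/n$ converges uniformly, $D$ is differentiable along the flow, a Dini condition holds, and $D^2$ is strictly positive.

### New results

**Theorem A.** *If $\Phi$ has a derivative $M$ with $\int|M|\log(2+|M|)\,d\mu<\infty$, then $U$ has purely absolutely continuous spectrum on $\operatorname{Ran}P=(\ker D)^\perp$.*

This contains the main theorem of [T2]. It also upgrades the mixing theorem for cocycles in [T3] to absolute continuity, under a weaker hypothesis. The degree may be discontinuous and may have a kernel, and $T$ need not be ergodic. The example $\Phi=1$ shows that no such conclusion holds on $\ker D$.

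Call $\phi:X\to G$ *admissible* if it satisfies the hypothesis of Theorem A in one faithful representation, and hence in every representation. For a smooth flow on a compact manifold, all Lipschitz cocycles are admissible.

**Corollary.** *Let $T$ be an ergodic translation of a torus, $(F_t)$ a linear flow, and $\phi$ an admissible cocycle whose degree in a faithful representation is not a.e. zero.*

1. *$T_\phi$ has countable Lebesgue spectrum on the sum of the subspaces $\operatorname{Ran}P$ over all Peter–Weyl components.*
2. *If $\alpha\notin\mathbb Q$, $r\in\mathbb Z\setminus\{0\}$, and $g:\mathbb T\to\mathbb R$ is absolutely continuous with $g'\in L\log L$, then*
$$(x,y)\mapsto(x+\alpha,\;y+rx+g(x))\tag{1}$$
*has countable Lebesgue spectrum on the orthocomplement of the functions of $x$.*
3. *If $G=\mathrm{SU}(2)$, the Koopman operator of $T_\phi$ is the direct sum of a countable Lebesgue part and infinitely many copies of the Koopman operator of $T$. In particular, it has no singular continuous spectrum.*

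For the converse direction, let $\Psi$ be a convex, strictly increasing function on $[0,\infty)$ with $\Psi(0)=0$ and $\Psi(2t)\le C\Psi(t)$. Let $W_\Psi$ be the Banach space of absolutely continuous $g:\mathbb T\to\mathbb R$ of mean zero with $\int\Psi(|g'|)<\infty$, normed by the Orlicz norm of $g'$.

**Theorem B.** *Let $r\in\mathbb Z\setminus\{0\}$. The map (1) has purely singular spectrum for a residual set of $g\in W_\Psi$ in each of the following cases:*

*(a) $\Psi(t)=t$, and $\alpha$ is any irrational number;*

*(b) $\Psi(t)=o(t\log t/\log\log t)$ as $t\to\infty$, and $\alpha=[0;1^4,2^4,3^4,\dots]$.*

Part (a) answers the question in [KL]. Part (b) shows that Theorem A fails in $L\log^sL$ for every $s<1$. I do not determine what happens within the remaining factor $\log\log t$.

### Method and conventions

At each dyadic time scale we construct an approximate time operator, a bounded analogue of the conjugate operators in [T2, T3]. We then show that square-summable errors suffice for absolute continuity, in the spirit of Kakutani's theorem on product measures [Kak]. A convexity argument supplies the square summability.

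We write $\mathbb T=\mathbb R/\mathbb Z$, $e(\theta)=e^{2\pi i\theta}$ and $N_k=2^k$. The symbol $|\cdot|$ denotes the Euclidean or Hilbert–Schmidt norm, and $\|\cdot\|$ the Hilbert space norm. The spectral measure of $f$ is $\sigma_f$. Invariant null sets are discarded without comment.

We use three standard facts.

- The ergodic maximal function of an $L\log L$ function is integrable (Wiener).
- For $h\in L^1$, we have $t^{-1}\int_0^t|h(F_sx)-h(x)|\,ds\to0$ a.e. as $t\downarrow0$.
- For Hermitian matrices, $|h(Y)-h(Y')|\le\operatorname{Lip}(h)|Y-Y'|$. This follows by expanding in the two eigenbases.

## 2. Approximate time operators

In this section $U$ is any unitary operator on a Hilbert space $\mathcal H$. Define
$$\tau_N(f)=\inf_B\ \max_{0\le n\le N}\|(B-n/N)U^nf\|,$$
where $B$ ranges over the bounded self-adjoint operators. For $k\ge1$ put
$$w_k(n)=\sqrt{2/N_k}\,\sin(\pi n/N_k)\,\mathbf 1_{[0,N_k]}(n),\qquad \nu_k(\theta)=\Big|\sum_nw_k(n)e(n\theta)\Big|^2 .$$
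Parseval's identity, applied to $w_k$ and to its first difference, shows that $\nu_k$ is a probability density with $\int_{-1/2}^{1/2}\theta^2\nu_k\,d\theta\le CN_k^{-2}$. Also
$$(\sigma_f*\nu_k)(\theta)=\Big\|\sum_nw_k(n)e(-n\theta)U^nf\Big\|^2.\tag{2}$$

**Proposition 1.** *Let $(f_k)_{k\ge l}$ be a bounded sequence such that*
$$\sum_k\tau_{N_k}(f_k)^2<\infty,\qquad \sum_{k>l}\|(\sigma_{f_k}-\sigma_{f_{k-1}})*\nu_k\|_{L^1(\mathbb T)}<\infty .$$
*Then every weak limit point $f$ of $(f_k)$ has an absolutely continuous spectral measure.*

*Proof.* Let $b_k$ be the terms of the second series. By the moment bound, the convolutions $\rho_k=\nu_k*\nu_{k+1}*\cdots$ exist and tend weakly to $\delta_0$. The densities $p_k=\sigma_{f_k}*\rho_k$ satisfy
$$\|p_k*\nu_{k-1}-p_{k-1}\|_{L^1}\le b_k.\tag{3}$$

Let $G(\theta)$ be the vector inside the norm in (2), with $f=f_k$. Then $\sqrt{p_k(\theta)}$ is the norm of $G(\theta-\cdot)$ in $L^2(\rho_{k+1};\mathcal H)$. For self-adjoint $B$, the operator $e(N_ksB)$ is unitary. Hence
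$$\int\big(\sqrt{p_k(\theta-s)}-\sqrt{p_k(\theta)}\big)^2d\theta\le\int\|G(\theta-s)-e(N_ksB)G(\theta)\|^2d\theta .$$
The right side equals $\sum_nw_k(n)^2\|(e(ns)-e(N_ksB))U^nf_k\|^2$. The spectral theorem for $B$ therefore gives
$$\int\big(\sqrt{p_k(\theta-s)}-\sqrt{p_k(\theta)}\big)^2d\theta\le(2\pi N_ks)^2\tau_{N_k}(f_k)^2.\tag{4}$$

For $\lambda>0$ let $\eta(u)=u^2/(u+\lambda)$, a convex 1-Lipschitz function on $[0,\infty)$. Since $\lambda(\sqrt a+\sqrt b)^2\le(a+\lambda)(b+\lambda)$,
$$\eta(a)-\eta(b)-\eta'(b)(a-b)=\frac{\lambda^2(a-b)^2}{(a+\lambda)(b+\lambda)^2}\le(\sqrt a-\sqrt b)^2 .$$
By convexity, it follows that $\mathbb E\eta(Y)-\eta(\mathbb EY)\le\mathbb E(\sqrt Y-\sqrt b)^2$ for every integrable $Y\ge0$ and every $b\ge0$.

Take $b=p_k(\theta)$ and $Y=p_k(\theta-s)$, where $s$ has density $\nu_{k-1}$. Integrating in $\theta$ and using (3) and (4), we obtain
$$\int\eta(p_k)\le\int\eta(p_{k-1})+C\tau_{N_k}(f_k)^2+b_k,$$
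with $C$ independent of $\lambda$. The errors are summable, and $\int\eta(p_j)\to0$ as $\lambda\to\infty$ for each fixed $j$. Thus $\gamma(\lambda):=\limsup_k\int\eta(p_k)$ tends to $0$ as $\lambda\to\infty$.

We have $u\le\lambda+2\eta(u)$. For continuous $0\le h\le1$, weak lower semicontinuity now gives
$$\int h\,d\sigma_f\le\limsup_k\int h\,d\sigma_{f_k}=\limsup_k\int hp_k\le\lambda\int h+2\gamma(\lambda).$$
Hence $\sigma_f$ vanishes on compact null sets. ∎

**Lemma 2.** *Let $\mathcal A_N=\frac1N\sum_{n=0}^{N-1}U^n$. If $4\mid N$, then*
$$\|\mathcal A_Nf\|\le\tfrac{\sqrt3}2\|\mathcal A_{N/4}f\|+4\tau_N(f).$$

*Proof.* Write $\mathcal A_Nf=\frac14\sum_{j=0}^3v_j$, where $v_j=U^{jN/4}\mathcal A_{N/4}f$. Fix $B$ and put $\tau=\max_n\|(B-n/N)U^nf\|$. Let $E_j$ be the spectral projection of $B$ on $[\frac{j-1}4,\frac{j+2}4)$.

The vector $v_j$ is an average of vectors $U^nf$ with $n/N\in[\frac j4,\frac{j+1}4)$, so $\|(1-E_j)v_j\|\le4\tau$. Since $\sum E_j\le3$, Cauchy–Schwarz gives
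$$\Big\|\sum E_jv_j\Big\|^2\le3\sum\|v_j\|^2=12\|\mathcal A_{N/4}f\|^2.$$
Combine these bounds and take the infimum over $B$. ∎

## 3. Oscillation estimates from $L\log L$

For an integrable function $g$ on $[0,1]$ with values in a Euclidean space, put
$$\operatorname{osc}g=\sup_{0\le y\le1}\Big|\int_0^yg-y\int_0^1g\Big|.$$
Suppose $g=(g_1,g_2)$, where $g_2>0$ is scalar and $|g_1|\le g_2$. For a dyadic interval $I$ with halves $I_\pm$, put $\mathsf m(I)=\int_Ig_2$ and $\mathsf d(I)=|\int_{I_-}g-\int_{I_+}g|$. Define
$$\Omega(g)=\frac{(\operatorname{osc}g)^2}{\int_0^1g_2},\qquad h_j(g)=\sum_{|I|=2^{-j}}\frac{\mathsf d(I)^2}{\mathsf m(I)}.$$

**Lemma 3.** $\ \Omega(g)\le C\sum_{j\ge0}2^{-j/2}h_j(g)$.

*Proof.* By homogeneity assume $\int g_2=1$. Let $\varepsilon>0$ be such that the sum is at most $\varepsilon^2$. We must show $\operatorname{osc}g\le C\varepsilon$, and we may assume $\varepsilon<1$.

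Put $r_j=2^j\max_{|I|=2^{-j}}\mathsf m(I)$. For $|I|=2^{-j}$,
$$\mathsf d(I)\le\varepsilon2^{-j/4}\sqrt{r_j},\qquad \mathsf m(I_\pm)\le\tfrac12(\mathsf m(I)+\mathsf d(I)).$$
Hence $\sqrt{r_{j+1}}\le\sqrt{r_j}+\frac12\varepsilon2^{3j/4}$. Choose $L$ with $2^{L-1}<1/\varepsilon\le2^L$. Since $r_0=1$, we get $r_j\le C$ for $j\le L$.

Interpolate the primitive of $g$ linearly on the dyadic intervals of length $2^{-j}$. For $j<L$, the interpolants of orders $j$ and $j+1$ differ by at most $\max_I\mathsf d(I)\le C\varepsilon2^{-j/4}$. The interpolant of order $L$ differs from the primitive by at most $C2^{-L}r_L\le C\varepsilon$. Summing proves the lemma. ∎

From now until the end of Section 5, assume the hypothesis of Theorem A. Fix $\Lambda\ge1$ and put
$$m=1+|M|,\qquad \ell=\frac1{1600\Lambda},\qquad t_k=\ell2^{-k}.$$
For $x\in X$ define two functions of $y\in[0,1)$:
$$g^T_{k,x}(y)=\big(\mathcal U^jM(x),\,m(T^jx)\big)\ \text{ with }j=\lfloor N_ky\rfloor,\qquad g^F_{k,x}(y)=(M,m)(F_{yt_k}x).$$

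**Lemma 4.** $\ \displaystyle\sum_{k\ge0}\int\big(\Omega(g^T_{k,x})+\Omega(g^F_{k,x})\big)\,d\mu(x)<\infty$.

*Proof.* The function $\Gamma(v)=(1+|v|)\log(1+|v|)-|v|$ is nonnegative and has Hessian at least $(1+|v|)^{-1}$.

Let $g$ be one of the functions above, and let $a,b$ be its averages over the two halves of $[0,1]$. Since $g_2\ge1$, we have $1+|v|\le4\int g_2$ on the segment $[a,b]$. Therefore
$$h_0(g)=\frac{|a-b|^2}{4\int g_2}\le8\Big(\frac{\Gamma(a)+\Gamma(b)}2-\Gamma\Big(\frac{a+b}2\Big)\Big).$$

For $\bullet=T,F$ put $\gamma_k^\bullet=\int\Gamma(\int_0^1g^\bullet_{k,x})\,d\mu$. By Jensen's inequality, $0\le\gamma^\bullet_k\le\int\Gamma(M,m)\,d\mu<\infty$. The measure $\mu$ is invariant and conjugations are isometries. Hence
$$\int h_0(g^T_{k,x})\,d\mu\le8(\gamma^T_{k-1}-\gamma^T_k)\quad(k\ge1),\qquad \int h_0(g^F_{k,x})\,d\mu\le8(\gamma^F_{k+1}-\gamma^F_k).$$
Both sequences are thus summable in $k$. By the same invariance,
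$$\int h_j(g^T_{k,x})\,d\mu=\int h_0(g^T_{k-j,x})\,d\mu\quad(j<k),\qquad \int h_j(g^F_{k,x})\,d\mu=\int h_0(g^F_{k+j,x})\,d\mu,$$
while $h_j(g^T_{k,x})=0$ for $j\ge k$. Apply Lemma 3. ∎

## 4. The degree at a finite scale

The next lemma handles noncommutativity. Write $\operatorname{Ad}_KY=KYK^{-1}$ and $\|\rho\|_{BV}=\sup|\rho|+\operatorname{Var}\rho$.

**Lemma 5.** *Let $A_0,\dots,A_{N-1}$ be integrable skew-Hermitian matrix functions on $[0,1]$ with $\sum_j\int|A_j|\le\delta:=1/32$. Let $L_j'=A_jL_j$ and $L_j(0)=1$. Put*
$$K_n=L_0\cdots L_{n-1},\qquad \Sigma_n=\sum_{j<n}\operatorname{Ad}_{K_j}A_j,\qquad H=\int_0^1\Sigma_N,$$
$$\varepsilon=\int_0^1\max_{n\le N}\big|\Sigma_n-\tfrac nN\Sigma_N\big|+\sum_j\operatorname{osc}A_j .$$
*Then, for $0\le n\le n'\le N$, $0\le s\le1$ and every real Lipschitz function $\rho$,*
$$|K_n(s)-e^{snH/N}|\le C\varepsilon,\tag{5}$$
$$\Big|\int_0^1\rho\,K_n^{-1}(\Sigma_{n'}-\Sigma_n)K_n-\frac{n'-n}N\Big(\int_0^1\rho\Big)H\Big|\le C\|\rho\|_{BV}\,\varepsilon.\tag{6}$$

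*Proof.* We have $K_n'=\Sigma_nK_n$ and $|H|\le\delta$. The variation of $K_n(s)$, in either $n$ or $s$, is at most $\delta$.

Put $Z_n(s)=\int_0^s\Sigma_n$, $\bar A_j=\int_0^1A_j$ and $Y_n=\sum_{j<n}\bar A_j$. Then $|Z_n-\frac nNZ_N|\le\varepsilon$. Let
$$a=\sup_s|Z_N(s)-sH|,\qquad b=\max_n|Y_n-\tfrac nNH|,\qquad \kappa=\sup_{s,n}|K_n(s)-e^{snH/N}|.$$

The derivative of $e^{-snH/N}K_n(s)$ is $e^{-snH/N}(\Sigma_n-\frac nNH)K_n$. The primitive of the middle factor is bounded by $\varepsilon+a$. Integration by parts gives $\kappa\le2(\varepsilon+a)$.

Next,
$$\begin{aligned}Z_n(s)-sY_n={}&\sum_{j<n}\int_0^s\operatorname{Ad}_{K_j}(A_j-\bar A_j)+\int_0^s\sum_{j<n}(\operatorname{Ad}_{K_j}-1)\Big(\bar A_j-\frac HN\Big)\\&+\int_0^s\frac1N\sum_{j<n}(\operatorname{Ad}_{K_j}-1)H .\end{aligned}$$
The first term is at most $2\varepsilon$, by integration by parts. The second is at most $4\delta b$, by summation by parts in $j$. The third is at most $2\delta\kappa$, because $H$ commutes with its exponentials. Thus
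$$|Z_n(s)-sY_n|\le E:=2\varepsilon+4\delta b+2\delta\kappa .$$

Taking $s=1$ gives $b\le E+\varepsilon$. Taking $n=N$ gives $a\le2E$. Hence $E\le(2+8\delta)\varepsilon+12\delta E$, so $E\le4\varepsilon$ and $a,\kappa\le C\varepsilon$. This proves (5).

The primitive of $\Sigma_{n'}-\Sigma_n-\frac{n'-n}NH$ is now $O(\varepsilon)$. Integrate by parts against $\rho\operatorname{Ad}_{K_n^{-1}}$, and use $K_n^{-1}HK_n=H+O(\varepsilon)$. This proves (6). ∎

Let $R_n=\sum_{j<n}m\circ T^j$ and $\rho_0(s)=(1-|s-1|)_+$. Define
$$(D_k,m_k)(x)=\frac1{N_k}\int_0^2\rho_0(s)\,(S_{N_k},R_{N_k})(F_{st_k}x)\,ds .$$
Then $|D_k|\le m_k$, and
$$D_k\to D,\qquad m_k\to m_\infty:=\lim R_n/n<\infty\qquad\text{a.e.}\tag{7}$$
To see this, note that $r_L=\sup_{n\ge L}|S_n/n-D|$ is integrable by Wiener's theorem and decreases to $0$ a.e. Lebesgue differentiation along the flow, applied to $D$ and $r_L$, gives $\limsup_k|D_k-D|\le r_L$ a.e. for every $L$. The proof for $m_k$ is the same.

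Truncate these functions by setting
$$\hat m_k=\min(m_k,3\Lambda),\qquad \hat D_k=\min\{1,(3-m_k/\Lambda)_+\}\,D_k .$$
The pair $(\hat D_k,\hat m_k)$ is a fixed bounded Lipschitz function of $(D_k,m_k)$ on the cone $|D_k|\le m_k$. It is constant where $m_k\ge3\Lambda$, and $\hat D_k=D_k$ where $m_k\le2\Lambda$.

We identify scalar functions with multiples of the identity matrix. Constants may now depend on $d$ and $\Lambda$.

**Proposition 6.** *There are functions $\epsilon_k\ge0$, $k\ge2$, with $\sum\|\epsilon_k\|^2<\infty$ and the following properties. For $Y_k=\hat D_k$ and for $Y_k=\hat m_k$,*
$$|Y_k-Y_{k-1}|\le\epsilon_k,\qquad |\mathcal U^nY_k-Y_k|\le\epsilon_k,\qquad |Y_k\circ F_r-Y_k|\le(r/t_k)^{1/2}\epsilon_k\tag{8}$$
*whenever $0\le n\le N_k$ and $0\le r\le t_k$. Moreover, if $0\le n\le N_k$ and $m_k(T^nx)\le2\Lambda$, then*
$$\big|\Phi_n(F_{t_k}x)\Phi_n(x)^{-1}-e^{int_k\hat D_k(x)}\big|\le\epsilon_k(x).\tag{9}$$

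*Proof.* Put $N=2N_k$ and $t=4t_k$, so that $Nt=8\ell$. Define
$$\omega_k(x)=\int_0^1\Omega(g^T_{k+1,F_{st}x})\,ds+\frac1N\sum_{j<N}\Omega(g^F_{k-2,T^jx}).$$
By Lemma 4, $\sum_k\int\omega_k<\infty$. We show that $\epsilon_k=C\sqrt{\omega_k}$ works.

Fix $x$. Write $\omega=\omega_k(x)$ and $(\bar D,\bar m)=\frac1N\int_0^1(S_N,R_N)(F_{st}x)\,ds$. In Lemma 5 take
$$A_j(s)=it\operatorname{Ad}_{\Phi_j(x)}M(F_{st}T^jx).$$
Then $L_j(s)=\Phi_j(x)\Phi(F_{st}T^jx)\Phi_{j+1}(x)^{-1}$. Consequently
$$K_n(s)=\Phi_n(F_{st}x)\Phi_n(x)^{-1},\qquad \Sigma_n(s)=itS_n(F_{st}x),\qquad H=8i\ell\bar D,$$
$$K_n^{-1}(\Sigma_{n'}-\Sigma_n)K_n(s)=it\operatorname{Ad}_{\Phi_n(x)}S_{n'-n}(F_{st}T^nx).$$
Cauchy–Schwarz gives $\varepsilon\le C\ell\sqrt{\bar m\omega}$. The smallness hypothesis of Lemma 5 holds if $\bar m\le6\Lambda$.

Apply (6) with the following three choices:

- $n'=n+N_k$ and $\rho(s)=4\rho_0(4s)$;
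- $(n,n')=(0,N_{k-1})$ and $\rho(s)=2\rho_0(2s)$;
- $(n,n')=(0,N_k)$ and $\rho(s)=4\rho_0(4s-r/t_k)-4\rho_0(4s)$.

The last weight has integral zero and $BV$ norm $O(r/t_k)$. For $\bar m\le6\Lambda$ we obtain
$$|\mathcal U^nD_k(x)-\bar D|+|D_{k-1}(x)-\bar D|\le C\sqrt{\bar m\omega},\qquad |D_k(F_rx)-D_k(x)|\le C\frac r{t_k}\sqrt{\bar m\omega}.\tag{10}$$

Now apply the same argument to the scalars $A_j(s)=i\gamma t\,m(F_{st}T^jx)$, with $\gamma>0$ small enough for Lemma 5, and divide by $\gamma$. With no restriction on $\bar m$, this gives
$$|m_k(T^nx)-\bar m|+|m_{k-1}(x)-\bar m|\le C\sqrt{\bar m\omega},\qquad |m_k(F_rx)-m_k(x)|\le C\frac r{t_k}\sqrt{\bar m\omega}.\tag{11}$$

Since $\bar m\ge1$, there is a constant $\omega_0>0$ such that, when $\omega<\omega_0$, all values of $m_k$ and $m_{k-1}$ in (11) exceed $\bar m/2$. We distinguish three cases.

*Case 1: $\omega<\omega_0$ and $\bar m>6\Lambda$.* All these values exceed $3\Lambda$. The differences in (8) vanish, and (9) is vacuous.

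*Case 2: $\omega<\omega_0$ and $\bar m\le6\Lambda$.* Estimate (8) follows from (10) and (11). If $m_k(T^nx)\le2\Lambda$, then $\mathcal U^n\hat D_k(x)=\mathcal U^nD_k(x)$. Hence $\hat D_k(x)=\bar D+O(\sqrt\omega)$ by (8) and (10). Now (5) with $s=1/4$ gives (9).

*Case 3: $\omega\ge\omega_0$.* By boundedness, only the last estimate in (8) needs proof. We may assume that $m_k(x)$ or $m_k(F_rx)$ is less than $3\Lambda$. Then (11) gives $\bar m\le C(\Lambda+\omega)\le C\omega$. Directly from their definitions, $D_k$ and $m_k$ change by at most $C(r/t_k)\bar m$ between $x$ and $F_rx$. Since $Y_k$ is bounded,
$$|Y_k(F_rx)-Y_k(x)|^2\le C|Y_k(F_rx)-Y_k(x)|\le C(r/t_k)\,\omega .\qquad∎$$

The next lemma turns (9) into an approximate time operator.

**Lemma 7.** *Let $E$ be a finite-dimensional Hilbert space, and let $Vu=u\circ F_t$ on $L^2(X;E)$. Let $J(x)$ be a measurable family of self-adjoint operators on $E$ with spectrum in $[-1,1]$. Let $q:[-1,1]\to\mathbb R$ be Lipschitz. There is a bounded self-adjoint $B$ such that, whenever $|u|\le1$ and $0\le y\le1$,*
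$$\|(B-y)u\|\le C_q\big(\|Vu-e^{iyJ}u\|+\|J\circ F_t-J\|\big)+\|(Jq(J)-1)u\|.$$

*Proof.* Choose a smooth real function $h$ on the unit circle with $h(e^{ia})=a$ for $|a|\le1$. Put
$$B=\tfrac12\big(q(J)h(V)+h(V)q(J)\big).$$
Let $\delta=\|Vu-e^{iyJ}u\|+\|J\circ F_t-J\|$. For $g=1$ or $g=q$, and $j\in\mathbb Z$, put $v_j=g(J)e^{ijyJ}u$.

The function $a\mapsto g(a)e^{ijya}$ is bounded and has Lipschitz constant $O(1+|j|)$. Thus $\|Vv_j-v_{j+1}\|\le C(1+|j|)\delta$, and so $\|V^jv_0-v_j\|\le Cj^2\delta$. Summing the Fourier series of $h$ gives
$$\|h(V)g(J)u-yJg(J)u\|\le C\delta.$$
Hence $\|Bu-yJq(J)u\|\le C\delta$. ∎

## 5. Proof of Theorem A

Let $\mathcal D$ be the space of bounded $\psi:X\to\mathbb C^d$ with $\|\psi\circ F_t-\psi\|=O(|t|)$. It is dense, because it contains the averages of bounded functions over short flow intervals. Fix $\psi,\varphi\in\mathcal D$ with $|\psi|,|\varphi|\le1$.

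We will approximate $P\psi$ weakly by absolutely continuous vectors. Constants may depend on $\Phi,\Lambda,\psi,\varphi$, but not on the indices $k,l,L$.

### Step 1. The approximating vectors

Let $I=\{a\in\mathbb R:2/\Lambda\le|a|\le3/\Lambda\}$. Let $p:\mathbb R\to[0,1]$ be Lipschitz, equal to $0$ for $|a|\le2/\Lambda$ and to $1$ for $|a|\ge3/\Lambda$. Define
$$P_k=p(\hat D_k),\qquad \beta_k=1-\min\big\{1,\ (2-\hat m_k/\Lambda)_+,\ \Lambda\operatorname{dist}(\operatorname{spec}\hat D_k,I)\big\},$$
$$C_k=(1-\beta_k^2)P_k,\qquad C_k^\perp=(1-\beta_k^2)(1-P_k).$$
These are Lipschitz functions of $(\hat D_k,\hat m_k)$ that commute with conjugation. After multiplying $\epsilon_k$ by a constant, all four sequences satisfy (8).

Wherever $\beta_k<1$, we have $m_k<2\Lambda$, the spectrum of $\hat D_k$ misses $I$, and $P_k$ is an orthogonal projection.

Let $X_\Lambda$ be the set where $m_\infty<\Lambda$ and every nonzero eigenvalue of $D$ has modulus greater than $4/\Lambda$. Then $\mu(X_\Lambda)\to1$ as $\Lambda\to\infty$. By (7),
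$$\beta_k=0\ \text{ eventually},\qquad P_k\to P\qquad\text{a.e. on }X_\Lambda.\tag{12}$$

Fix $l\ge2$ and put
$$f_k=C_kC_{k-1}\cdots C_l\,\psi\qquad(k\ge l).$$
Then $|f_k|\le1$, $P_kf_k=f_k$, and $f_k=0$ where $\beta_k=1$. For $k>l$,
$$f_k-f_{k-1}=\zeta_k-\beta_k^2f_{k-1},\qquad \zeta_k=(1-\beta_k^2)(P_k-P_{k-1})f_{k-1}=-C_k^\perp f_{k-1}.\tag{13}$$
In particular $|\zeta_k|\le\epsilon_k$ and $P_k\zeta_k=0$. Since $|f_k|\le(1-\beta_k^2)|f_{k-1}|$, telescoping gives
$$\sum_{k>l}\beta_k^2|f_{k-1}|\le\mathbf 1_{E_l},\qquad E_l=\{x:\beta_k(x)\ne0\text{ for some }k>l\}.\tag{14}$$
The last estimate in (8) gives
$$\|f_k\circ F_{t_k}-f_k\|\le Ct_k+\sum_{j=l}^k2^{(j-k)/2}\|\epsilon_j\|.$$
Consequently
$$\sum_{k>l}\|f_k-f_{k-1}\|^2+\sum_{k\ge l}\|f_k\circ F_{t_k}-f_k\|^2\le C.\tag{15}$$

We also need the matrix functions
$$Z_k=(C_k^\perp\varphi)f_k^*,$$
viewed as vectors for the unitary operator $\mathcal U$. They satisfy $|Z_k|\le1$. By (8), estimate (15) also holds with $Z_k$ in place of $f_k$.

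### Step 2. Time operators

We claim that
$$\sum_{k\ge l}\big(\tau_{N_k}(f_k)^2+\tau_{N_k}(Z_k)^2\big)\le C,\tag{16}$$
where the two terms refer to $U$ and $\mathcal U$ respectively.

Fix a real Lipschitz function $q$ with $q(a)=1/a$ for $|a|\ge\ell/\Lambda$. Apply Lemma 7 with
$$t=t_k,\qquad J=\ell\hat D_k,\qquad u=U^nf_k,\qquad y=n/N_k .$$
Where $u(x)\ne0$ we have $m_k(T^nx)<2\Lambda$. Thus (9) gives
$$\|Vu-e^{iyJ}u\|\le\|\epsilon_k\|+\|f_k\circ F_{t_k}-f_k\|.$$
By (8), $\|J\circ F_{t_k}-J\|\le\|\epsilon_k\|$.

Put $q_0(a)=aq(a)-1$. Then $q_0(J)f_k=0$, and hence $q_0(\mathcal U^nJ)u=0$. By (8), $\|q_0(J)u\|\le C\|\epsilon_k\|$. The operator $B$ of Lemma 7 does not depend on $n$. Together with (15), this proves the claim for $f_k$.

For $Z_k$, let $E$ be the space of $d\times d$ matrices, and use the cocycle $\operatorname{Ad}_\Phi$ and the operator $J=\ell[\hat D_k,\,\cdot\,]$. Estimates (8) and (9) pass to this representation with different constants.

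Where $Z_k\ne0$, we have $\beta_k<1$ and $Z_k=(1-P_k)Z_kP_k$. So $Z_k$ is a combination of eigenvectors of $J$ with eigenvalues $\ell(a-b)$, where $|a|<2/\Lambda$ and $|b|>3/\Lambda$. Hence $q_0(J)Z_k=0$, and the same argument applies.

### Step 3. Weak limit points of $(f_k)$ are absolutely continuous

By (16), it remains to check the second hypothesis of Proposition 1.

Fix $k>l$ and $x\in X$. For a sequence $v=(v_n)$ in $\mathbb C^d$ write
$$G[v](\theta)=\sum_nw_k(n)e(-n\theta)v_n,\qquad |v|_w^2=\sum_nw_k(n)^2|v_n|^2=\int|G[v]|^2d\theta .$$
Put
$$u_n=U^nf_{k-1}(x),\qquad v_n=U^n\zeta_k(x),\qquad z_n=-\beta_k(T^nx)^2u_n.$$
By (2) and (13), $\|(\sigma_{f_k}-\sigma_{f_{k-1}})*\nu_k\|_{L^1}$ is at most the integral over $X$ of
$$|v+z|_w^2+2\int|\langle G[u],G[v]\rangle|\,d\theta+2|u|_w|z|_w.\tag{17}$$
The first term integrates to $\|f_k-f_{k-1}\|^2$.

For the second term, recall that $P_k\zeta_k=0$ and $|(1-P_k)f_{k-1}|\le\epsilon_k$. With (8), these give
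$$|v_n|\le\epsilon_k(T^nx),\qquad |P_k(x)v_n|\le\epsilon_k(x)|v_n|,\qquad |(1-P_k(x))u_n|\le\epsilon_k(x)+\epsilon_k(T^nx).$$
Now use the identity
$$\langle G[u],G[v]\rangle=\langle G[u],G[P_k(x)v]\rangle+\langle G[(1-P_k(x))u],G[v]\rangle .$$
By Cauchy–Schwarz in $\theta$ and then in $x$, the second term of (17) integrates to at most $6\|\epsilon_k\|^2$.

For the third term, (8) gives
$$|u|_w|z|_w\le(\beta_k(x)+\epsilon_k(x))^2|u|_w^2\le\sum_nw_k(n)^2\big(\beta_k(T^nx)+2\epsilon_k(x)\big)^2|u_n|^2 .$$
Its integral is at most $2\int\beta_k^2|f_{k-1}|^2+8\|\epsilon_k\|^2$.

All three bounds are summable in $k$, by (14) and (15). By Proposition 1, every weak limit point of $(f_k)$ is an absolutely continuous vector.

### Step 4. The limit points approximate $P\psi$

The increments of $f_k$ are only square summable, so this step needs cancellation. Put $\delta_l=(\sum_{k\ge l}\|\epsilon_k\|^2)^{1/2}$. We claim that
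$$|\langle f_L-f_l,\varphi\rangle|\le\mu(E_l)+C\delta_l\qquad(L>l).\tag{18}$$

Since $\zeta_k=(1-P_k)\zeta_k$,
$$\begin{aligned}\langle\zeta_k,\varphi\rangle&=\langle(P_k-P_{k-1})f_{k-1},C_k^\perp\varphi\rangle\\&=\langle P_k-P_{k-1},Z_k\rangle+O\big(\|\epsilon_k\|\,\|f_k-f_{k-1}\|\big).\end{aligned}$$
By (13)–(15), it therefore suffices to prove
$$\Big|\sum_{k=l+1}^L\langle P_k-P_{k-1},Z_k\rangle\Big|\le C\delta_l.\tag{19}$$

Let $\mathcal A_N$ now denote the ergodic averages of $\mathcal U$, and put $y_k=\|\mathcal A_{N_k}Z_k\|\le1$. For $k\ge l+2$, Lemma 2 gives
$$y_k\le\tfrac{\sqrt3}2y_{k-2}+\|Z_k-Z_{k-2}\|+4\tau_{N_k}(Z_k).$$
By (15) for $Z_k$ and (16), it follows that $\sum_{k\ge l}y_k^2\le C$.

Let $\Pi_k$ be the spectral projection of $\mathcal U$ on $\{e(\theta):|\theta|\le1/(4N_k)\}$. The spectral multiplier of $\mathcal A_{N_k}$ has modulus
$$\Big|\frac{\sin\pi N_k\theta}{N_k\sin\pi\theta}\Big|=\prod_{j=0}^{k-1}|\cos\pi2^j\theta|.$$
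This is at least $2/\pi$ for $|\theta|\le1/(2N_k)$, and at most $\cos(\pi/8)$ for $1/(4N_k)<|\theta|\le1/2$. Setting $Q_k=(1-\Pi_k)P_k$, we obtain
$$\|\Pi_{k-1}Z_k\|\le2y_k,\qquad \|Q_k\|\le C\|P_k-\mathcal A_{N_k}P_k\|\le C\|\epsilon_k\|.$$

Decompose
$$P_k-P_{k-1}=(\Pi_kP_k-\Pi_{k-1}P_{k-1})+(Q_k-Q_{k-1}).$$
The first bracket lies in $\operatorname{Ran}\Pi_{k-1}$ and has norm at most $C(\|\epsilon_k\|+\|\epsilon_{k-1}\|)$. Its contribution to (19) is at most $C\delta_l(\sum y_k^2)^{1/2}\le C\delta_l$.

By summation by parts, the second bracket contributes at most
$$\|Q_L\|+\|Q_l\|+\sum_{k>l}\|Q_k\|\,\|Z_{k+1}-Z_k\|\le C\delta_l .$$
This proves (19), and hence (18).

### Step 5. Conclusion

For each $\Lambda$ and $l$, choose a weak limit point $f^{\Lambda,l}$ of $(f_k)$. It is absolutely continuous, has norm at most $1$, and does not depend on $\varphi$. By (12), (18) and dominated convergence,
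$$\limsup_{l\to\infty}|\langle f^{\Lambda,l}-P\psi,\varphi\rangle|\le3\mu(X\setminus X_\Lambda).$$
The right side tends to $0$ as $\Lambda\to\infty$.

Let $\varphi_0$ be a singular vector. For any $\varphi\in\mathcal D$,
$$|\langle P\psi,\varphi_0\rangle|=|\langle P\psi-f^{\Lambda,l},\varphi_0\rangle|\le|\langle P\psi-f^{\Lambda,l},\varphi\rangle|+2\|\varphi-\varphi_0\|.$$
Apply the previous estimate to a multiple of $\varphi$. Let $l\to\infty$, then $\Lambda\to\infty$, then $\varphi\to\varphi_0$. This shows that $P\psi$ is orthogonal to the singular subspace. Since $\mathcal D$ is dense, Theorem A follows. ∎

## 6. Proof of the Corollary

The degrees have the form $iD_\pi=d\pi(\xi)$, where $\xi:X\to\mathfrak g$ is measurable and $\xi=\operatorname{Ad}_\phi(\xi\circ T)$.

(1) Multiplication by $e(\pm x_1)$ preserves each $\operatorname{Ran}P$ and translates spectral measures by an irrational number. If $P\ne0$, the maximal spectral type on $\operatorname{Ran}P$ is thus absolutely continuous and quasi-invariant under an irrational rotation. It is therefore Lebesgue, as in [ILR, F2].

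In tensor powers of a faithful representation, the eigenvalues of a nonzero element of $\mathfrak g$ are unbounded. Hence $P\ne0$ for infinitely many irreducible $\pi$, and the multiplicity is countably infinite.

(2) For the character $e(jy)$, the degree is the constant $2\pi jr$.

(3) We use Frączek's measurable diagonalisation [F2]. By ergodicity, $|\xi|$ is a nonzero constant. Thus $\xi=\operatorname{Ad}_\zeta\xi_0$ for a measurable $\zeta:X\to\mathrm{SU}(2)$ and a fixed diagonal $\xi_0\ne0$. The element $\zeta(x)^{-1}\phi(x)\zeta(Tx)$ commutes with $\xi_0$, so it is diagonal.

If $\dim\pi$ is even, then $\ker D_\pi=0$. If $\dim\pi$ is odd, then $\ker D_\pi(x)$ is spanned by $v(x)=\pi(\zeta(x))v_0$, where $v_0$ is a unit vector of weight zero. In that case $U(hv)=(h\circ T)v$ for every scalar $h\in L^2(X)$. ∎

## 7. Proof of Theorem B

The proof combines two known ideas. A non-integer jump produces singular spectrum, as shown by Iwanik, Lemańczyk and Mauduit [ILM]. Semicontinuity then transfers singularity to a residual set of regular functions, as in [Si, AD]. For part (b) we need a quantitative form of the first idea.

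### Reduction

The Koopman operator of (1) is the direct sum over $j\in\mathbb Z$ of
$$V_{j,g}f(x)=e\big(j(rx+g(x))\big)f(x+\alpha).$$
The operator $V_{0,g}$ has discrete spectrum. Fix $j\ne0$, and let $\sigma_g$ be the spectral measure of the function $1$ for $V_{j,g}$. Here $g$ may be any measurable real function.

The spectral measures of the characters are translates of $\sigma_g$. So $V_{j,g}$ is singular if and only if $\sigma_g$ is. We also use Helson's purity law [He]: $V_{j,g}$ is either absolutely continuous or singular. Indeed, its absolutely continuous subspace is invariant under multiplication by $e(\pm x)$, so it equals $L^2(E)$ for a rotation-invariant set $E$.

Define
$$\Delta(g)=\inf_Q\Big(\int|Q|^2d\theta+\int|1-Q|^2d\sigma_g\Big),$$
where $Q$ ranges over trigonometric polynomials. Then $\Delta(g)=0$ exactly when $\sigma_g$ is singular. In one direction, approximate the indicator of a null set carrying $\sigma_g$. In the other, $\Delta(g)\ge\int h/(1+h)$, where $h$ is the density of the absolutely continuous part of $\sigma_g$.

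Each Fourier coefficient of $\sigma_g$ is continuous under a.e. convergence of $g$. Hence $\Delta$ is upper semicontinuous under such convergence, and $\{\Delta<\delta\}$ is open in $W_\Psi$. By Baire's theorem, it suffices to show that this set is dense for every $\delta>0$ and every $j\ne0$.

By the doubling condition on $\Psi$, trigonometric polynomials are dense in $W_\Psi$, and $g_n\to0$ in $W_\Psi$ if and only if $\int\Psi(|g_n'|)\to0$. Fix a real trigonometric polynomial $g_0$ of mean zero. Writing $h^{(n)}$ for Birkhoff sums over the rotation, we have
$$|g_0^{(n)}|\le C\operatorname{dist}(n\alpha,\mathbb Z).\tag{20}$$

Let $s(x)=\{x\}-\frac12$. Let $s_\eta$ be the continuous function on $\mathbb T$ that equals $s$ outside $(-\eta,\eta)$ and is linear on $[-\eta,\eta]$. It has mean zero. We consider
$$g=g_0+\varepsilon s_\eta/j,\qquad \beta=jr+\varepsilon .$$
Outside $(-\eta,\eta)$, the weight of $V_{j,g}$ is $(-1)^{jr}e(\beta s+jg_0)$. Let $p_k/q_k$ be the convergents of $\alpha$.

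### Part (a)

The Denjoy–Koksma inequality bounds $|h^{(q_k)}|$ by the variation of $h$ when $h$ has mean zero. Thus $|s^{(q_k)}|\le2$. Along a subsequence, the distributions of $s^{(q_k)}$ converge to a compactly supported probability measure $\nu$.

The function $z\mapsto\int e(zy)\,d\nu(y)$ is entire and equals $1$ at $0$. It is therefore nonzero at $\beta=jr+\varepsilon$ for all sufficiently small $\varepsilon>0$.

For such $\varepsilon$, put $\tilde g=g_0+\varepsilon s/j$. By (20), $\langle V_{j,\tilde g}^{q_k}1,1\rangle$ does not tend to $0$. Hence $\sigma_{\tilde g}$ is not absolutely continuous, and purity gives $\Delta(\tilde g)=0$.

By upper semicontinuity, $\Delta(g)<\delta$ for small $\eta$. Also $\|(g-g_0)'\|_{L^1}\le2\varepsilon$, whatever $\eta$ is. This proves density.

### Part (b)

Here $q_{k+1}>k^4q_k$ and $\log q_k=O(k\log k)$. Fix an integer $A\ge1$. For a large integer $K$ put
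$$\varepsilon=\frac1{4K},\qquad L=AK,\qquad \eta=\frac1{K^4q_{2L}} .$$
Since $\log(1/\eta)=O(L\log L)$, the hypothesis on $\Psi$ gives $\eta\Psi(1/\eta)=o(L)$ as $K\to\infty$. By convexity,
$$\int\Psi(|(g-g_0)'|)\le\Psi(\varepsilon)+2\varepsilon\eta\Psi(1/\eta)\to0 .$$
Thus $g\to g_0$ in $W_\Psi$. It remains to show that $\limsup_{K\to\infty}\Delta(g)\le C/A$, with $C$ independent of $A$.

Let $L<k\le2L$, $1\le p\le K$ and $n=2pq_k$. Put $\zeta=\alpha-p_k/q_k$, so that $|\zeta|\le L^{-4}q_k^{-2}$. Exclude the points within $n|\zeta|$ of $q_k^{-1}\mathbb Z$, and those whose first $n$ iterates meet $(-\eta,\eta)$. The excluded set has measure $O(K^{-3})$.

On its complement, $s(x+i\alpha)=s(x+ip_k/q_k)+i\zeta$ for $0\le i<n$. The identity $\sum_{i<q}s(x+i/q)=s(qx)$ then gives
$$s_\eta^{(n)}(x)=s^{(n)}(x)=2p\,s(q_kx)+O(K^{-2}).$$
Using (20) and the fact that $n$ is even, we obtain
$$\big\|V_{j,g}^{2pq_k}1-e\big(2p\beta s(q_k\,\cdot)\big)\big\|=O(K^{-3/2}).\tag{21}$$

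Put $\chi(\theta)=\frac1K\sum_{p=1}^Ke(2p\theta)$ and
$$\kappa=\int_0^1\chi(\beta s(x))\,dx=\frac1K\sum_{p=1}^K\frac{\sin2\pi p\varepsilon}{2\pi p\beta}.$$
Since $2\pi p\varepsilon\le\pi/2$, we have $|\kappa|\ge c/K$.

The function $b=\chi(\beta s)-\kappa$ has mean zero and satisfies $|b|\le2$, $\|b\|^2\le C/K$ and $\operatorname{Var}b\le CK$. For $k<k'$, integration by parts gives
$$|\langle b(q_k\,\cdot),b(q_{k'}\,\cdot)\rangle|\le CKq_k/q_{k'}.$$
Therefore
$$\Big\|\sum_{L<k\le2L}b(q_k\,\cdot)\Big\|^2\le CL/K+CKL^{-3}\le CL/K.\tag{22}$$

Take
$$Q(\theta)=\frac1{L\kappa}\sum_{L<k\le2L}\chi(q_k\theta).$$
The frequencies $2pq_k$ are distinct, so
$$\int|Q|^2d\theta=\frac1{LK\kappa^2}\le\frac CA .$$
By (21) and (22),
$$\int|1-Q|^2d\sigma_g\le\frac2{L^2\kappa^2}\Big\|\sum_kb(q_k\,\cdot)\Big\|^2+O(K^{-1})\le\frac CA+O(K^{-1}).$$
Choosing first $A$ and then $K$ large proves density, and hence Theorem B. ∎
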